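\documentclass[12pt, a4paper, reqno, oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\def\ov{\overline}

\begin{document}

\title[Fitting height and a fixed-point-free automorphism]{The Fitting height of a finite group\\ with a fixed-point-free automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity. We prove the long-standing conjecture that a finite group with a fixed-point-free automorphism of order $n$ has Fitting height at most $\Omega(n)$. No coprimeness is assumed and no prime is excluded. The bound is attained for every $n$. More generally, an automorphism of order $n$ of a finite solvable group that normalizes a Sylow subgroup for each prime is fixed-point-free on at most $\Omega(n)$ factors of the lower Fitting series.
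\end{abstract}

\maketitle

\section*{Introduction}

An automorphism $\varphi$ of a finite group $G$ is \emph{fixed-point-free} if $C_G(\varphi)=1$. A group with such an automorphism is solvable~\cite{Row}. Its \emph{Fitting height} $h(G)$ is the least length of a normal series with nilpotent factors. We write $\Omega(n)$ for the number of prime factors of $n$, counted with multiplicity.

Thompson~\cite{Tho} proved that $G$ is nilpotent when $|\varphi|$ is prime. The expected generalization is the inequality $h(G)\leqslant\Omega(|\varphi|)$. For $(|G|,|\varphi|)=1$ it was established through the work of Shult, Gross, and Berger \cite{Shu,Gro,Ber}. Without coprimeness it has remained a conjecture, see \cite{Jab,EG24,Tur}. Our main result confirms it.

\begin{theorem}\label{th:main}
If a finite group $G$ has a fixed-point-free automorphism of order $n$, then $h(G)\leqslant\Omega(n)$.
\end{theorem}

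\begin{rem}
A bound exponential in $\Omega(n)$ follows from Dade's theorem on Carter subgroups~\cite{Dade}. Jabara~\cite{Jab} obtained $h(G)<7\Omega(n)^2$, and Ercan and G\"ulo\u{g}lu~\cite{EG24} obtained $h(G)\leqslant2\Omega(n)$ for $G$ of odd order. The exact bound was known in special cases: when $n$ is a product of two or three distinct primes (see~\cite{EG04}); when $n$ is squarefree and prime to $6$ and $|G|$ is odd~\cite{EG08}; and when $n=p^aq$ is prime to $6$ and $G$ has abelian Sylow $2$-subgroups~\cite{Erc}.
\end{rem}

\begin{rem}
The bound is attained for every $n$, by the following familiar construction. Let $\varphi$ be a fixed-point-free automorphism of $G$ of order $n$, and let $r$ be a prime. Take a prime $p\equiv1\pmod r$ not dividing $|G|$. Let a cyclic group $\langle\tau\rangle$ of order $nr$ act on $G$ through $\varphi$, and let $U$ be the $\F_p[G\rtimes\langle\tau\rangle]$-module induced from a faithful linear character of $\langle\tau^n\rangle$. Then $\tau$ is a fixed-point-free automorphism of $U\rtimes G$ of order $nr$, and $h(U\rtimes G)=h(G)+1$.
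\end{rem}

Theorem~\ref{th:main} is a special case of a statement that allows fixed points. The \emph{lower Fitting series} of a solvable group $G$ is defined as follows: $G_0=G$, and $G_{i+1}$ is the nilpotent residual of $G_i$.

\begin{theorem}\label{th:layers}
Let $G$ be a finite solvable group and $\varphi$ an automorphism of $G$ of order $n$. Suppose that $\varphi$ normalizes a Sylow $s$-subgroup of $G$ for every prime $s$. Then $\varphi$ is fixed-point-free on at most $\Omega(n)$ of the nontrivial factors $G_i/G_{i+1}$.
\end{theorem}

\begin{rem}
In particular, $h(G)\leqslant\Omega(n)+\mathbf{c}$, where $\mathbf{c}$ is the number of trivial factors in a $\langle\varphi\rangle$-composition series of $G$. The bound $2\Omega(n)+\mathbf{c}$ was proved in~\cite{EG24} for groups of odd order with a $\varphi$-invariant Sylow system. See also~\cite{GE26} for bounds involving $\mathbf{c}$.
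\end{rem}

The proof also yields information about element orders in extensions. For prime $n$, the next statement is a familiar property of Frobenius groups.

\begin{corollary}\label{c:orders}
Let $\varphi$ be a fixed-point-free automorphism of order $n>1$ of a finite group $G$, and let $U$ be an irreducible $\F_p[G\rtimes\langle\varphi\rangle]$-module with $h(G/C_G(U))=\Omega(n)$. Then $U\rtimes\langle\varphi\rangle$ has an element of order $pn$.
\end{corollary}

The proof resembles that of the nonsolvability criterion of Wang, Vasil'ev, Grechkoseeva, and Zhurtov \cite[Theorem~1]{WVGZ}. There a missing element order is read as a missing fixed point. It is followed through consecutive sections of a solvable group until the fixed point is forced to appear, for instance by Mazurov's lemma on Frobenius groups or by a lemma of Hall--Higman type \cite[Lemmas 1.5 and 1.6]{WVGZ}. That argument needs only a few sections. To pass through arbitrarily many, we carry along a binomial $x^M-c$ dividing the minimal polynomial of $\varphi$. We show that $M$ is never lost, and that it gains a prime factor at each section without fixed points. The two lemmas just mentioned are analogous to Lemmas~\ref{l:moved} and~\ref{l:fixed} below.

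The use of minimal polynomials in length problems goes back to Hall and Higman~\cite{HH}, and it underlies the coprime theory \cite{Shu,Gro,Ber}. The choice of a minimal normal subgroup in Lemma~\ref{l:special} and the counting of orbits in Lemma~\ref{l:count} are adapted from~\cite{HH}. The exceptional cases of the Hall--Higman theorem are overcome as follows: if $\varphi$ has no fixed points in the center of a nonabelian section, then the relevant binomial occurs there twice.

The classification of finite simple groups is used only for the solvability of $G$ in Theorem~\ref{th:main} and Corollary~\ref{c:orders}. We do not treat the analogous conjecture for noncyclic nilpotent groups of automorphisms.

Section~1 contains notation and some Clifford theory. Section~2 deals with minimal polynomials in normalizers of groups of symplectic type. The theorems and the corollary are proved in Section~3.

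\section{Preliminaries}

For a prime $q$, we write $m_q$ and $m_{q'}$ for the $q$-part and the $q'$-part of an integer $m$. The order of a root of unity $c$ is $o(c)$. All modules are finite-dimensional.

\begin{lemma}[{\cite[Section 10.1]{Gor}}]\label{l:fpf}
A fixed-point-free automorphism of a finite group is fixed-point-free on every invariant section, and it normalizes a Sylow $s$-subgroup for every prime $s$.
\end{lemma}

\begin{lemma}\label{l:special}
Let $K$ be a normal subgroup of a finite group $X$, and suppose that the nilpotent residual $K^*$ of $K$ is nilpotent and nontrivial. Then $X$ has normal subgroups $P_0<P\leq K^*$ such that
\begin{enumerate}
\item[(1)] $P$ is a $q$-group for some prime $q$;
\item[(2)] $P/P_0$ is a chief factor of $X$ centralized by $K^*$ but not by $K$;
\item[(3)] $P_0\leq Z(P)$, and all $q'$-elements of $K$ centralize $P_0$.
\end{enumerate}
\end{lemma}

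\begin{proof}
Since $K$ is not nilpotent, it acts nontrivially on some chief factor of $X$ below $K^*$. Choose a normal subgroup $P\leq K^*$ of $X$ minimal subject to containing such a factor, and let $P/P_0$ be a chief factor. By minimality, $P$ is a $q$-group, and $K$ centralizes all chief factors below $P_0$ but not $P/P_0$. The nilpotent normal subgroup $K^*$ centralizes every chief factor.

Let $O$ be generated by the $q'$-elements of $K$. Then $O$ centralizes $P_0$. It does not centralize $P/P_0$, because a normal $q$-subgroup of an irreducible linear group in characteristic $q$ is trivial. Hence $[P,O]$ covers $P/P_0$, and $[P,O]=P$ by minimality. So $P\leq O$, and $P$ centralizes $P_0$.
\end{proof}

Let $\psi$ be an invertible linear map of a space $W$ over a field $F$ of prime characteristic, and let $g$ be a polynomial over $\ov F$. We say that $g$ \emph{occurs $w$ times} in $W$ if at least $w$ invariant factors of $\psi$ are divisible by $g$. Equivalently, $W\otimes\ov F$ has a $\psi$-submodule that is a direct sum of $w$ copies of $\ov F[x]/(g)$. Thus $g$ \emph{occurs} in $W$ when it divides the minimal polynomial. If $g$ occurs $w$ times in a section of $W$, then it does so in $W$.

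We call $\psi$ \emph{$m$-full} on $W$ if $x^m-c$ occurs in $W$ for some $c\neq0$. This property is unchanged when $\psi$ is multiplied by a scalar. The following observation will be used often:
\begin{equation}\label{eq:ind}
\parbox{0.85\textwidth}{if $W=W_0\oplus W_0\psi\oplus\dots\oplus W_0\psi^{t-1}$ and $\psi^t$ acts on $W_0$ with minimal polynomial $\mu(x)$, then $\psi$ has minimal polynomial $\mu(x^t)$ on $W$.}
\end{equation}

In the rest of this section, $Q$ is a finite group and $k=\ov\F_p$, where $p$ does not divide $|Q|$. We identify irreducible $kQ$-modules with their characters. For an automorphism $\psi$ of $Q$, a \emph{$(Q,\psi)$-module} is a module over $k$ for the extension of $Q$ by an infinite cyclic group whose generator acts as $\psi$.

\begin{lemma}\label{l:cliff}
Let $\theta$ be an irreducible character of $Q$ whose $\psi$-orbit has length $t$. Let $S$ afford $\theta$, and let $g\in GL(S)$ induce $\psi^t$.
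\begin{enumerate}
\item[(1)] Every composition factor of a $(Q,\psi)$-module is isomorphic to a submodule.
\item[(2)] If $g$ is $m$-full on $S$, then $\psi$ is $tm$-full on every $(Q,\psi)$-module containing $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $(Q,\psi)$-module is a direct sum of submodules corresponding to the $\psi$-orbits on irreducible characters. The summand for the orbit of $\theta$ is induced from $S\otimes S'$, where $\psi^t$ acts as $g\otimes g'$. Its submodules correspond to the $g'$-invariant subspaces of $S'$, and the types of its composition factors correspond to the eigenvalues of $g'$. Each eigenvalue has an eigenvector, which gives (1). On the irreducible submodule defined by an eigenvector, (2) follows from~\eqref{eq:ind}.
\end{proof}

We say that $\theta$ is \emph{$M$-full for $\psi$} if $\psi$ is $M$-full on every $(Q,\psi)$-module containing $\theta$. By Item~2 with $m=1$, the character $\theta$ is always $t$-full.

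\begin{lemma}\label{l:power}
Let $\theta$ be $M$-full for an automorphism $\varphi$ of $Q$, and let $D$ be a $(Q,\varphi)$-module. Put $\psi=\varphi^j$ and $m=M/(M,j)$. Let $N$ be a composition factor of the $(Q,\psi)$-module $D$ that contains $\theta$. Then $x^m-c$ occurs in $N$, with respect to $\psi$, for some $c\neq0$.

If $j$ divides $M$ and $C_D(\varphi)=0$, then $c$ can be chosen so that, in addition,
\begin{enumerate}
\item[(1)] $c\neq1$;
\item[(2)] if $N$ is isomorphic to its conjugate under $\varphi^i$ for some $i$ with $0<i<j$, then $x^m-c$ occurs twice in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a composition factor $N'$ of the $(Q,\varphi)$-module $D$ that involves $N$. It has a $\varphi$-submodule $k[x]/(x^M-c')$. By Clifford's theorem, $N'$ is a direct sum of $\varphi$-conjugates of $N$, so $\psi$ has the same minimal polynomial on $N$ and on $N'$. The minimal polynomial of $x^j$ on $k[x]/(x^M-c')$ is $x^m-c$, where $c=(c')^{j/(M,j)}$. This proves the first claim.

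Suppose that $j$ divides $M$ and $C_D(\varphi)=0$. Then $c=c'$, and $c'\neq1$ because $1$ is not an eigenvalue of $\varphi$. For (2), put $e=(i,j)$, and let $N''$ be an irreducible $(Q,\varphi^e)$-submodule of $N'$ containing a copy of $N$. The module $N$ is $\varphi^e$-invariant, the quotient $\langle\varphi^e\rangle/\langle\psi\rangle$ is cyclic, and $k$ is algebraically closed. Hence $N''$ restricts to $N$. By the previous paragraph with $e$ in place of $j$, the module $N''$ has a $\varphi^e$-submodule $k[x]/(x^{M/e}-c)$. As a $\psi$-module, this is a direct sum of $j/e\geqslant2$ copies of $k[x]/(x^m-c)$.
\end{proof}

\section{Minimal polynomials and groups of symplectic type}

Throughout this section, $W$ is a space over $k=\ov\F_p$, and $E$ is an irreducible $q$-subgroup of $GL(W)$, $q\neq p$, such that $T=E/Z(E)$ is elementary abelian. An element $\psi\in GL(W)$ normalizing $E$ is fixed. We allow $|\psi|$ to be divisible by $p$ and by $q$.

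The center $Z(E)$ consists of scalars, and commutation defines a $\psi$-invariant alternating form on the $\F_q$-space $T$. We have $|T|=(\dim W)^2$ by \cite[Theorem~2.31]{Isa}, so a transversal to $Z(E)$ in $E$ is a basis of $\End W$. For a subspace $Y$ of $T$, let $\widetilde Y$ be its preimage in $E$, and let $\A(Y)$ be the span of $\widetilde Y$ in $\End W$. This is a semisimple algebra of dimension $|Y|$.

\begin{lemma}\label{l:count}
Let $Y$ be a $\psi$-invariant subspace of $T$ such that $\psi^\ell$ centralizes $\widetilde Y$. Put
$$\Delta=\sum_{t=1}^{\ell-1}|Y:C_Y(\psi^t)|^{-1}.$$
If $m$ divides $\ell$ and $(m-1)\Delta<1$, then $\psi$ is $m$-full on $W$.
\end{lemma}

\begin{proof}
Conjugation by $\psi$ permutes the simple ideals of $\A=\A(Y)$. Consider an orbit of length $t$ and an ideal $\A_1\simeq\End S$ in it. Then $t$ divides $\ell$, and $\psi^t$ acts on $\A_1$ as conjugation by some $g\in GL(S)$ with $g^{\ell/t}$ scalar. Let $\delta$ be the degree of the minimal polynomial of $g$.

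By the Jordan normal form, $\dim C_{\A_1}(g)$ is a sum of squares of $\delta$ positive integers whose sum is $\dim S$. It is therefore at least $\dim\A_1/\delta$. So the fixed points of $\psi$ make up at least $1/(t\delta)$ of the dimension of the sum of the ideals in this orbit. Choosing the orbit with $t\delta$ maximal, we get $\dim C_\A(\psi)\geqslant|Y|/(t\delta)$.

On the other hand, $\psi$ permutes the lines spanned by the elements of $\widetilde Y$. Hence $\dim C_\A(\psi)$ is at most the number of $\psi$-orbits on $Y$, which is $|Y|(1+\Delta)/\ell$. Thus
$$t\delta\geqslant\ell/(1+\Delta)>\ell-\ell/m.$$

We have $W\A_1=S\otimes S'$, where $\psi^t$ acts as $g\otimes g'$. An eigenvector of $g'$ gives a $\psi^t$-invariant copy of $S$. By~\eqref{eq:ind}, on the sum of its translates the minimal polynomial of $\psi$ has degree $t\delta$ and divides some $x^\ell-\gamma$. Write $x^\ell-\gamma$ as a product of $\ell/m$ binomials of degree $m$. The minimal polynomial is obtained from this product by deleting fewer than $\ell/m$ linear factors, so one of the binomials survives.
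\end{proof}

\begin{lemma}\label{l:46}
Let $q=2$ and $m\in\{4,6\}$. Suppose that $T$ has a $\psi$-submodule $Y\simeq\F_2[x]/(x^m-1)$ such that $\psi^m$ centralizes $\widetilde Y$. Then $\psi$ is $m$-full on $W$.
\end{lemma}

\begin{proof}
By~\eqref{eq:ind}, it suffices to find a nonzero idempotent $e\in\A(Y)$ whose $m$ conjugates $e,e^\psi,\dots,e^{\psi^{m-1}}$ are pairwise orthogonal. The idempotents below are nonzero because a transversal to $Z(E)$ is linearly independent.

Let $m=4$. Lift a generator of $Y$ and rescale it to an element $y_0$ with $y_0^2=1$. Put $y_i=y_0^{\psi^i}$, so that $y_4=y_0$. Any two of these elements commute or anticommute, and the sign is the same for all pairs $y_i,y_{i+1}$. Hence $z_0=y_0y_2$ commutes with $y_1$ and $y_3$, and so with $z_1=y_1y_3=z_0^\psi$.

If $y_0$ and $y_2$ anticommute, then $z_1^\psi=-z_0$, and $\psi$ permutes the four joint eigenprojections of $z_0$ and $z_1$ cyclically. If they commute, then $z_1^\psi=z_0$ and $y_3=y_1z_1$, and we take
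$$e=(1+z_0)(1-z_1)(1+y_1)/8.$$

Let $m=6$. Then $Y=Y_1\oplus Y_2$, where $Y_1=\ker(\psi+1)^2$ and $Y_2=\ker(\psi^2+\psi+1)^2$, and these summands are orthogonal. The subspace $I=Y_2(1+\psi^3)$ has dimension $2$, and it is isotropic because $\psi^3$ is an involutory isometry of $Y$. So $\A(I)$ is commutative. The map $\psi$ acts on its four primitive idempotents as an affine map with linear part of order $3$. Let $e_1$ be one of them with an orbit of length $3$.

Lift a generator of $Y_1$ to $y_0$ with $y_0^2=1$, and put $y_1=y_0^\psi$. We have $y_0^{\psi^2}=\pm y_0$ and $y_0^{\psi^6}=y_0$, so $y_1^\psi=y_0$. Put $e_2=(1+y_0)(1-y_1)/4$ if $y_0$ and $y_1$ commute, and $e_2=(1+\sqrt{-1}\,y_0y_1)/2$ otherwise. Then $\psi$ interchanges $e_2$ with an idempotent orthogonal to it. Since $\A(I)$ and $\A(Y_1)$ commute, $e=e_1e_2$ is as required.
\end{proof}

\begin{lemma}\label{l:hh}
Let $c\in\ov\F_q^{\,\times}$ have order $r$, and let $x^m-c$ occur in a $\psi$-invariant subspace $Y$ of $T$. If $c=1$, assume also that $\psi^m$ centralizes $\widetilde Y$.
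\begin{enumerate}
\item[(1)] If $c\neq1$ and $x^m-c$ occurs twice in $Y$, then $\psi$ is $mr$-full on $W$.
\item[(2)] In any case $\psi$ is $m$-full on $W$, except possibly when $q=2$, $c=1$, $m\in\{3,5\}$, and $x^m-1$ does not occur twice in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the minimal polynomial of $c$ over $\F_q$, and put $u=q^{\deg f}$, so that $r\leqslant u-1$. Suppose that $x^m-c$ occurs $w$ times in $Y$. Invariant factors are defined over $\F_q$, so $f(x^m)$ also occurs $w$ times. We may therefore replace $Y$ by a direct sum of $w$ copies of $\F_q[x]/(f(x^m))$. Put $v=u^w$ and $\ell=mr$. Then $|Y|=v^m$, and $\psi^\ell$ centralizes $Y$.

In fact $\psi^\ell$ centralizes $\widetilde Y$. For $c=1$ this is assumed. For $c\neq1$, commutation with $\psi^\ell$ is a $\psi$-invariant homomorphism $Y\to Z(E)$, and it is trivial because $Y=[Y,\psi]$.

We estimate the number $\Delta$ of Lemma~\ref{l:count}. Let $0<t<\ell$, and let $c'$ be a root of $f$. The greatest common divisor of $x^t-1$ and $x^m-c'$ has degree at most $(t,m)$, and it equals $1$ unless $r$ divides $t/(t,m)$. So $|C_Y(\psi^t)|\leqslant v^{(t,m)}$, and $C_Y(\psi^t)=0$ unless $r$ divides $t/(t,m)$. This divisibility fails when $m$ divides $t$. When it holds, $r$ is prime to $m/(t,m)$, so it holds for at most one $t$ in each residue class modulo $m$. Therefore
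$$\Delta\leqslant m(r-1)v^{-m}+\sigma(v,m),\qquad\text{where}\quad\sigma(v,m)=\sum_{i=1}^{m-1}v^{(i,m)-m}.$$

(1) Take $w=2$. Here $u\geqslant3$, $\sigma(u^2,m)\leqslant(m-1)u^{-m}$, and $m(r-1)\leqslant u^m$. Hence $\Delta\leqslant mu^{-m}$, and
$$(mr-1)\Delta<m^2(u-1)u^{-m}\leqslant1.$$
Now apply Lemma~\ref{l:count} with $mr$ in place of $m$.

(2) We may assume that $m\geqslant2$. By Lemma~\ref{l:count}, it is enough to check that $(m-1)\Delta<1$. At most one $i$ has $(i,m)>m/3$, so
\begin{equation}\label{eq:sigma}
\sigma(v,m)\leqslant v^{-m/2}+(m-2)v^{-2m/3}.
\end{equation}

Let $u\geqslant3$, and take $w=1$. If $m=2$, then $\Delta\leqslant2(u-2)/u^2+1/u<1$. If $m\geqslant3$, then $\Delta\leqslant m3^{-m}+\sigma(3,m)$. For $m=3,4,5$, this bounds $(m-1)\Delta$ by $2/3$, $19/27$, $68/243$, respectively. For $m\geqslant6$, the bound on $(m-1)\Delta$ given by~\eqref{eq:sigma} decreases with $m$, and it equals $345/729$ at $m=6$.

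Let $u=2$, that is, $q=2$ and $c=1$. With $w=1$ we have $\Delta\leqslant\sigma(2,m)$. For $m=2,7,8,9,10$, the number $(m-1)\sigma(2,m)$ equals $1/2$, $9/16$, $7/8$, $7/16$, $63/128$, respectively. For $m\geqslant11$, the bound given by~\eqref{eq:sigma} decreases with $m$, and it is less than $0.8$ at $m=11$. The values $m=4,6$ are covered by Lemma~\ref{l:46}. Finally, if $m\in\{3,5\}$ and $w=2$, then $(m-1)\Delta\leqslant(m-1)^24^{1-m}<1$.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and~\ref{th:layers}}

Let $G$ and $\varphi$ satisfy the hypotheses of Theorem~\ref{th:layers}, and put $\Gamma=G\rtimes\langle\varphi\rangle$. Call an index $i<h(G)$ \emph{free} if $\varphi$ is fixed-point-free on $G_i/G_{i+1}$. Let $\nu(d)$ be the number of free indices less than $d$. The \emph{height} of a $\Gamma$-module $U$ is $h(G/C_G(U))$, that is, the least $d$ for which $G_d$ acts trivially on $U$.

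\begin{lemma}\label{l:main}
Let $U$ be an irreducible $\F_p\Gamma$-module of height $d\geqslant1$. Then $\Gamma/C_\Gamma(U)$ has a nontrivial normal subgroup $P$ of prime power order, lying in the image of $G_{d-1}$, with the following property. There are an irreducible constituent $\theta$ of the $P$-module $U\otimes\ov\F_p$ and an integer $M$ such that $\Omega(M)\geqslant\nu(d)$, $\varphi^M$ fixes $\theta$, and $\theta$ is $M$-full for $\varphi$.
\end{lemma}

Such a subgroup $P$ is necessarily a $p'$-group, and $C_U(Z(P))=0$, because $U$ is irreducible and faithful for $\Gamma/C_\Gamma(U)$.

We prove Lemma~\ref{l:main} by induction on the height. For height $1$, let $P$ be a minimal normal subgroup of $\Gamma/C_\Gamma(U)$ in the image of $G$. Let $\theta$ be any constituent, and let $M$ be the length of its $\varphi$-orbit. Then $\theta$ is $M$-full. If $0$ is free, then $[P,\varphi]=P$. Since $\theta$ is a nontrivial linear character, we get $M>1$, as required.

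Now let $U$ have height $d+1$, where $d\geqslant1$. We fix notation for the inductive step, which will be completed by Lemmas~\ref{l:moved} and~\ref{l:fixed}.

\medskip

Apply Lemma~\ref{l:special} to $\Gamma/C_\Gamma(U)$ and the image of $G_{d-1}$. We obtain $q$-groups $P_0<P$, where $q\neq p$. The group $P$ is a $\varphi$-invariant section of $G_d/G_{d+1}$. The module $V=P/P_0$ and its dual $D=\Hom(V,\F_q)$ are irreducible $\F_q\Gamma$-modules of height $d$. By induction, $\Gamma/C_\Gamma(D)$ has a nontrivial normal $s$-subgroup $Q$, $s\neq q$, in the image of $G_{d-1}$, and there are a constituent $\eta$ of the $Q$-module $D\otimes\ov\F_q$ and an integer $M$ such that
$$\Omega(M)\geqslant\nu(d),\qquad \varphi^M\text{ fixes }\eta,\qquad \eta\text{ is $M$-full for }\varphi.$$

The preimage of $Q$ in $G_{d-1}$ is normal in $\Gamma$, so it has a $\varphi$-invariant Sylow $s$-subgroup $Q_1$. This subgroup maps onto $Q$ and centralizes $P_0$. The kernel $C_{Q_1}(V)$ centralizes both $P/P_0$ and $P_0$, and hence $P$. Thus $Q$ acts on $P$, compatibly with $\varphi$, and it permutes the irreducible constituents of the $P$-module $U\otimes\ov\F_p$. By the Frattini argument, $N_\Gamma(Q_1)$ is irreducible on $D$.

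Let $\theta$ be one of these constituents. Its restriction to $P_0$ is a multiple of a linear character $\lambda$. Identifying the $q$th roots of unity with $\F_q$, we obtain a $Q$-invariant alternating form
$$\beta(xP_0,yP_0)=\lambda([x,y])$$
on $V$. Let $R$ be its radical. We regard $\beta$ also as a map $V\to D$. Its image $L$ is the annihilator of $R$, and $L\simeq V/R$.

The preimage of $R$ in $P$ is $Z(\theta)$. By \cite[Corollary~2.30 and Theorem~2.31]{Isa}, the irreducible characters of $P$ over $\lambda$ correspond bijectively to the extensions of $\lambda$ to $Z(\theta)$. Since $C_R(Q)=0$, coprime action on the abelian group $Z(\theta)/\ker\lambda$ shows that exactly one extension is $Q$-invariant. Dividing by it, we identify the irreducible characters of $P$ over $\lambda$ with the elements of
$$R^*=\Hom(R,\F_q)=D/L.$$
This identification respects the actions of $Q$ and of the stabilizer of $\lambda$ in $\langle\varphi\rangle$. Let $\rho\in R^*$ correspond to $\theta$.

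As $P$ is faithful on $U$ and $[P,Q]\neq1$, we can choose $\theta$ so that it is not a $Q$-invariant linear character. Then either $\rho\neq0$, or $\rho=0$ and $L\neq0$. Let $J$ be the span of the $Q$-orbit of $\rho$ in the first case, and let $J=L$ in the second. In both cases $J$ is a nonzero $Q$-section of $D$. All irreducible $\F_qQ$-constituents of $D$ are conjugate under $N_\Gamma(Q_1)$. So, after replacing $\theta$ by a conjugate under this group, we may assume that
$$J\otimes\ov\F_q\ \text{ contains }\ \eta.$$

Let $j$ be the length of the $\varphi$-orbit of $\lambda$. Put $\psi=\varphi^j$ and $m=M/(M,j)$, so that $jm$ is the least common multiple of $j$ and $M$. Call the step \emph{tight} if $d$ is free and $j$ divides $M$. In that case $\varphi$ is fixed-point-free on $V$, $D$, and $P_0$ by Lemma~\ref{l:fpf}.

It suffices to find a constituent $\theta'$ and an integer $M'$ such that
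\begin{equation}\label{eq:goal}
\parbox{0.85\textwidth}{$\varphi^{M'}$ fixes $\theta'$, the character $\theta'$ is $M'$-full for $\varphi$, $jm$ divides $M'$, and $M'\neq jm$ if the step is tight.}
\end{equation}
Indeed, $M$ then divides $M'$. If $d$ is free, then $M'\neq M$, because either the step is tight or $jm\neq M$. So $\Omega(M')\geqslant\nu(d+1)$.

\begin{lemma}\label{l:moved}
If $\rho\neq0$, then \eqref{eq:goal} holds for some $Q$-conjugate $\theta'$ of $\theta$.
\end{lemma}

\begin{proof}
Let $J'$ be the $\psi$-submodule of $R^*$ generated by $J$. It is $Q$-invariant, and $J'\otimes\ov\F_q$ contains $\eta$. By Lemma~\ref{l:power}, some $x^m-c$ occurs in $J'$, with $c\neq1$ if the step is tight. This binomial has a root $\xi$ of order $m_{q'}\,o(c)$, and the multiplicity of $\xi$ is $m_q$.

The minimal polynomial of $\psi$ on $J'$ is the least common multiple of the annihilating polynomials of the $Q$-conjugates of $\rho$. Hence some conjugate $\rho'$ has annihilating polynomial divisible by $(x-\xi)^{m_q}$. If $t$ is the length of the $\psi$-orbit of $\rho'$, then $(x-\xi)^{m_q}$ divides $x^t-1$. So $m\,o(c)$ divides $t$.

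Let $\theta'$ correspond to $\rho'$. Its stabilizer in $\langle\varphi\rangle$ fixes $\lambda$, so its $\varphi$-orbit has length $M'=jt$. By Lemma~\ref{l:cliff}, $\theta'$ is $M'$-full.
\end{proof}

\begin{lemma}\label{l:fixed}
If $\rho=0$, then \eqref{eq:goal} holds for $\theta'=\theta$.
\end{lemma}

\begin{proof}
Here $\theta$ is fixed by $Q$ and $\psi$, and its $\varphi$-orbit has length $j$. Let $W$ afford $\theta$, and let $E=P/\ker\theta\leq GL(W)$. Choose an element of $GL(W)$ inducing $\psi$ on $E$, and denote it by $\psi$ as well. We are in the setting of Section~2, with $T=V/R$. The group $Q$ acts on $E$ and centralizes $Z(E)$, and $T\simeq L\simeq T^*$ as modules for $Q$ and $\psi$.

By Lemma~\ref{l:cliff}, it is enough to prove that $\psi$ is $m$-full on $W$, and that in a tight step it is $mr$-full for some $r>1$. Write $\ov L=L\otimes\ov\F_q$. Let $N$ be an irreducible $(Q,\psi)$-submodule of $\ov L$ containing $\eta$, and take the binomial $x^m-c$ provided by Lemma~\ref{l:power}.

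Suppose first that the step is tight, so that $c\neq1$. The character $\prod_{i=0}^{j-1}\lambda^{\varphi^i}$ of $P_0$ is $\varphi$-invariant. It is trivial, since $[P_0,\varphi]=P_0$. Therefore $\sum_{i=0}^{j-1}\beta^{\varphi^i}=0$. Comparing images, we obtain
$$L\subseteq L\varphi+L\varphi^2+\dots+L\varphi^{j-1}.$$
So $N$ is a composition factor of $\ov L\varphi^i$ for some $i$ with $0<i<j$. Equivalently, the conjugate $N_1$ of $N$ under $\varphi^{-i}$ is a composition factor of $\ov L$. By Lemma~\ref{l:cliff}, it is isomorphic to a submodule.

If $N_1\not\simeq N$, then $\ov L$ contains $N\oplus N_1$, and $\psi$ has the same minimal polynomial on both summands. If $N_1\simeq N$, we use Item~2 of Lemma~\ref{l:power}. In either case $x^m-c$ occurs twice in $T$. By Item~1 of Lemma~\ref{l:hh}, $\psi$ is $m\,o(c)$-full on $W$.

Suppose now that the step is not tight. If $c\neq1$, then Item~2 of Lemma~\ref{l:hh} applies with $Y=T$. So let $c=1$. Put $b=\psi^m$ and $Z=Z(Q)$, and let
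$$Y=C_T(b)\cap C_T([Z,b]).$$
This subspace is invariant under $Z$ and $\psi$, because $[Z,b]\langle b\rangle$ is normal in $Z\langle\psi\rangle$. Since $M$ divides $jm$, the element $b$ fixes all $\psi$-conjugates of $\eta$. Hence $[Z,b]$ acts trivially on $N$, and $x^m-1$ occurs in $Y$.

We claim that $b$ centralizes $\widetilde Y$. The $q'$-group $[Z,b]$ centralizes $Y$ and $Z(E)$, and hence $\widetilde Y$. So the actions of $b$ and $Z$ on $\widetilde Y$ commute, and the homomorphism $Y\to Z(E)$ given by commutation with $b$ is $Z$-invariant. But $C_V(Z)=0$, so $Y=[Y,Z]$, and this homomorphism is trivial.

By Item~2 of Lemma~\ref{l:hh}, it remains to show that $x^m-1$ occurs twice in $Y$ when $q=2$ and $m\in\{3,5\}$. In this case $|Q|$ is odd, so the nontrivial character $\eta$ differs from its dual $\eta^*$. The $\psi$-orbit of $\eta$ has length dividing $m$, which is odd. So this orbit does not contain $\eta^*$, and $N^*\not\simeq N$. Since $T\simeq T^*$, Lemma~\ref{l:cliff} shows that $\ov L$ contains $N\oplus N^*$. The group $[Z,b]$ acts trivially on both summands, and $x^m-1$ occurs in each of them. Thus $x^m-1$ occurs twice in $Y$.
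\end{proof}

This completes the induction, and Lemma~\ref{l:main} is proved.

\begin{proof}[Proof of Theorem~\ref{th:layers}]
Put $h=h(G)$. We must show that $\nu(h)\leqslant\Omega(n)$. This is clear for $h\leqslant1$, so let $h\geqslant2$. By Lemma~\ref{l:special} with $X=\Gamma$ and $K=G_{h-2}$, the group $\Gamma$ has a chief factor $U$ of height $h-1$ inside $G_{h-1}$. By Lemma~\ref{l:main}, the minimal polynomial of $\varphi$ on $U$ is divisible by some $x^M-c$ with $\Omega(M)\geqslant\nu(h-1)$.

Then $x^M-c$ divides $x^n-1$. The order of $x$ modulo $x^M-c$ is $M\,o(c)$, so $M\,o(c)$ divides $n$. If $h-1$ is free, then $C_U(\varphi)=0$, and so $c\neq1$. In all cases
$$\Omega(n)\geqslant\Omega(M)+\Omega(o(c))\geqslant\nu(h).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The group $G$ is solvable by~\cite{Row}. By Lemma~\ref{l:fpf}, Theorem~\ref{th:layers} applies, and all $h(G)$ indices are free.
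\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:orders}]
All indices are free. By Lemma~\ref{l:main}, the minimal polynomial of $\varphi$ on $U$ is divisible by some $x^M-c$ with $\Omega(M)\geqslant\Omega(n)$. As above, $M\,o(c)$ divides $n$, so this minimal polynomial is $x^n-1$. Choose $u\in U$ with $u(1+\varphi+\dots+\varphi^{n-1})\neq0$. Then the element $\varphi u$ of $U\rtimes\langle\varphi\rangle$ has order $pn$.
\end{proof}

\end{document}
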